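# Rational homological instability for moduli spaces of smooth 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that homological stability with rational coefficients fails for the moduli space of every simply-connected closed smooth 4-manifold. In each even degree $k\ge4$, all but finitely many stabilization maps have an infinite-dimensional kernel or an infinite-dimensional cokernel. The same holds for discrete diffeomorphism groups and for mapping class groups. In these degrees this strengthens a theorem of Konno and Lin, who found 2-torsion classes obstructing stability along a subsequence. It also answers a question of Auckly and Ruberman. Our classes are detected by cup powers of a one-parameter Seiberg–Witten cocycle.

## 1. Introduction

### 1.1. Background and setup

Let $X$ be a simply-connected closed oriented smooth 4-manifold, and let $\mathring X$ be the complement of an open 4-disk. Put
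$$X_N=X\#N(S^2\times S^2),\qquad G_N=\mathrm{Diff}_\partial(\mathring X_N).$$
Here $\mathrm{Diff}_\partial$ is the group of diffeomorphisms equal to the identity near the boundary, with the $C^\infty$-topology. We write $G_N^\delta$ for the underlying discrete group. Attaching $([0,1]\times S^3)\#S^2\times S^2$ to the boundary and extending by the identity defines the stabilization map $s_N:G_N\to G_{N+1}$.

In dimension 2, and in even dimensions at least 6, the analogous maps induce isomorphisms on the $k$-th homology of classifying spaces once $N$ is large compared with $k$. This is due to Harer [Ha] and to Galatius and Randal-Williams [GRW].

Konno and Lin [KL, Theorems 1.1 and 1.2] showed that dimension 4 is different. For each $k>0$ they found an infinite sequence of $N$ for which $H_k(BG_N;\mathbb Z)$ contains a class of order 2 that is killed by $s_N$ and does not come from $BG_{N-k-1}$. Konno [Ko] then found a summand $(\mathbb Z/2)^\infty$ in the kernel of stabilization for the manifolds $E(n)\#k(S^2\times S^2)$. For related results in degree 1, see Baraglia [Ba1, Ba2].

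These unstable classes vanish rationally. Auckly and Ruberman [AR] proved rational instability for the Torelli group and for the identity component. In the introduction of that paper they raised the problem of doing so for the whole diffeomorphism group. We solve this problem.

### 1.2. Rational homological instability

**Theorem 1.1 (Rational instability: concise version).** *For every simply-connected closed oriented smooth 4-manifold $X$ there is an integer $N_0$ with the following property. For every even $k\ge4$ and every $N\ge N_0+k$, the map*
$$s_{N,*}:H_k(BG_N;\mathbb Q)\to H_k(BG_{N+1};\mathbb Q)$$
*has infinite-dimensional kernel if $b^+(X)+N$ is even, and infinite-dimensional cokernel if $b^+(X)+N$ is odd. The same holds for the groups $G_N^\delta$ and for the mapping class groups $\pi_0G_N$.*

If $b_2(X)$ is odd, the theorem can be applied to both orientations of $X$. In that case the kernel and the cokernel are both infinite-dimensional for all large $N$.

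One family of classes accounts for all three kinds of groups.

**Theorem 1.2 (Rational instability: precise version).** *For $X$ as above there is an integer $N_0$ with the following property. Let $k\ge4$ be even, let $N\ge N_0+k$, and suppose that $b^+(X)+N$ is even. Then there are classes $\beta_1,\beta_2,\ldots\in H_k(BG_N^\delta;\mathbb Z)$ such that:*

**(a) [Topologically trivial]** *Each $\beta_m$ maps to zero in $H_k(B\mathrm{Homeo}_\partial(\mathring X_N)^\delta;\mathbb Z)$.*

**(b) [Non-injective]** *Each $\beta_m$ maps to zero in $H_k(BG_{N+1}^\delta;\mathbb Z)$.*

**(c) [Non-surjective]** *The images of the $\beta_m$ in $H_k(B\pi_0G_N;\mathbb Q)$ are linearly independent modulo the image of $H_k(B\pi_0G_{N-1};\mathbb Q)$.*

*Remark 1.3.* In even degrees $k\ge4$ this improves [KL, Theorems 1.1 and 1.2] in four respects.

- A class of order 2 is replaced by a free abelian group of infinite rank.
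- Stability fails at every $N$ in a linear range, rather than along a subsequence.
- Surjectivity fails for a specified single map, rather than for a composite of $k+1$ maps.
- The classes survive in the mapping class group.

We do not decide whether $s_{N,*}$ is eventually a rational isomorphism when $k=2$ or $k$ is odd. For relative homology, Theorem 1.1 does cover every degree $j\ge4$: the group $H_j(BG_{N+1},BG_N;\mathbb Q)$ is infinite-dimensional for all large $N$ with $b^+(X)+N+j$ odd.

### 1.3. Smooth and topological moduli spaces

The classes remain independent when the disk is filled in.

**Corollary 1.4 (BDiff vs. BHomeo).** *For $X,k,N$ as in Theorem 1.2, the kernel of*
$$H_k(B\mathrm{Diff}^+(X_N);\mathbb Q)\to H_k(B\mathrm{Homeo}^+(X_N);\mathbb Q)$$
*is infinite-dimensional.*

For example, $H_4(B\mathrm{Diff}^+(\#^NS^2\times S^2);\mathbb Q)$ is infinite-dimensional for all large even $N$. By contrast, the moduli space of a simply-connected closed manifold of even dimension at least 6 has finitely generated homology in each degree [BKK].

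### 1.4. Tool: cup powers of the Seiberg–Witten cocycle

Ruberman's one-parameter Seiberg–Witten invariants [Ru1, Ru2] form a 1-cocycle on the mapping class group, with values in the vector space spanned by spin$^c$ structures. Compare [Ba1] and [KL, §2.1]. The coefficients are twisted by the action on the orientation of $H^+$, and Konno and Lin remove this twist by reducing mod 2. We remove it by taking an even cup power. We then extract numbers by imposing congruences between the spin$^c$ structures in the different factors, which extends the use of divisibility in [Ko, Ba1].

The main task is to find cycles on which these products are nonzero. We use diffeomorphisms of $Y\#S^2\times S^2$ that have disjoint supports but all involve the same summand $S^2\times S^2$. They come from Wall's construction with loops of embedded circles [Wa1], and are close relatives of the barbell diffeomorphisms of [BG]. Their commutativity determines the cocycle from a single wall-crossing calculation.

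As in [Ru1, KL], the classes $\beta_m$ are differences of families built from two smooth structures on $Y$ that agree after one stabilization.

### 1.5. Outline

Section 2 defines the characteristic classes and proves that they vanish on the image of stabilization. Section 3 evaluates them on tori of commuting diffeomorphisms. Section 4 deduces the main results from a geography statement, which is proved in Section 5.

From now on, closed 4-manifolds are smooth, oriented and simply connected, and diffeomorphisms preserve orientation. We write $H(Y)$ for $H_2(Y;\mathbb Z)=H^2(Y;\mathbb Z)$ and identify spin$^c$ structures with characteristic elements. For $b^+(Y)\ge2$ we put
$$\mathcal{SW}_Y=\sum_K \mathrm{SW}(Y,K)[K]\in\mathbb Z[H(Y)].$$
The sum is over characteristic $K$ with $K^2=2\chi(Y)+3\sigma(Y)$. Those $K$ with nonzero coefficient are called basic classes.

## 2. The characteristic classes

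### 2.1. The Seiberg–Witten cocycle

Let $Z$ be a closed 4-manifold with $b^+(Z)\ge3$, and orient $H^+(Z)$. Let
$$\mathcal S(Z)=\{c\in H(Z)\text{ characteristic}\mid c^2=2\chi(Z)+3\sigma(Z)-4\}$$
be the set of spin$^c$ structures of formal dimension $-1$. A diffeomorphism $f$ acts on the space $\mathbb Q[\mathcal S(Z)]$ of finite linear combinations by
$$f[c]=o(f)[f_*c],$$
where $o(f)=\pm1$ records its effect on the orientation of $H^+(Z)$.

A *parameter* is a pair consisting of a metric and a self-dual perturbation. Call it *good* if the Seiberg–Witten equations have no solution for any $c\in\mathcal S(Z)$. Generic parameters are good.

Counting solutions with signs along a generic path between good parameters $p,p'$ gives an element $n(p,p')\in\mathbb Q[\mathcal S(Z)]$. By [Ru2, §2], only finitely many $c$ contribute, the count is independent of the path, and
$$n(p,p')+n(p',p'')=n(p,p''),\qquad n(fp,fp')=f\,n(p,p').$$
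Hence $z(f)=n(p,fp)$ satisfies $z(fg)=z(f)+fz(g)$. A different choice of $p$ changes $z$ by a coboundary. An isotopy of $f$ moves $fp$ through good parameters, so $z$ is a cocycle on $\pi_0\mathrm{Diff}^+(Z)$.

We write $z(f)_c$ for the coefficient of $[c]$ in $z(f)$. For commuting $f$ and $g$, the cocycle identity gives
$$(f-1)z(g)=(g-1)z(f).\tag{1}$$

### 2.2. The classes $\kappa_q$

Let $W$ be closed with $b^+(W)\ge3$, and put $G=\mathrm{Diff}_\partial(\mathring W)$. Let $\widehat W=W\#\overline{\mathbb{CP}}{}^2$ be the blow-up inside the removed disk, with exceptional class $E$. Then $G\subset\mathrm{Diff}^+(\widehat W)$, and $c\mapsto c+E$ is a $G$-equivariant injection $\mathcal S(W)\to\mathcal S(\widehat W)$. If $z$ is the cocycle of $\widehat W$, then
$$\zeta(g)=\sum_{c\in\mathcal S(W)}z(g)_{c+E}\,[c]$$
is a cocycle on $\pi_0G$ with values in $\mathbb Q[\mathcal S(W)]$. The blow-up makes room for an auxiliary diffeomorphism $h_0$, defined in §2.3.

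Fix an even integer $k\ge4$ and distinct primes $p_{ij}\ge5$ for $1\le i<j\le k$. Let $q$ be a prime larger than all $p_{ij}$. For elements $c_1,\dots,c_k$ of a lattice, put
$$\varphi_q(c_1,\dots,c_k)=\begin{cases}1&\text{if }c_i\equiv c_j \pmod{q\,p_{ij}}\text{ for all }i<j,\\0&\text{otherwise.}\end{cases}$$
Extend $\varphi_q$ multilinearly to $\mathbb Q[\mathcal S(W)]$. This form is $G$-invariant, because automorphisms preserve congruences and $o(g)^k=1$.

**Definition 2.1.** Let $\kappa_q=\varphi_q([\zeta]^{\cup k})\in H^k(B\pi_0G;\mathbb Q)$. It is represented by the cocycle
$$(g_1,\dots,g_k)\mapsto\varphi_q\big(\zeta(g_1),\,g_1\zeta(g_2),\,\dots,\,g_1\cdots g_{k-1}\zeta(g_k)\big).$$

Since $k$ is even, $\kappa_q$ is independent of the orientation of $H^+$. We use the same symbol for its pull-backs to $BG$ and $BG^\delta$.

### 2.3. Diffeomorphisms from loops of circles

Let $Y$ be closed with $b^+(Y)\ge2$, and let $D\subset Y$ be the disk to be removed. Let $\gamma$ be a small unknotted circle away from $D$. Frame a tube $\gamma\times D^3$ so that surgery gives $W=Y\#S^2\times S^2$. Let $F\in H(W)$ be the class of the sphere $\mathrm{pt}\times\partial D^3$. Thus $F^2=0$ and $F^\perp=H(Y)\oplus\mathbb ZF$.

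Let $\Sigma_1,\dots,\Sigma_k$ be pairwise disjoint immersed spheres in $Y$, away from $D$ and $\gamma$, with classes $v_1,\dots,v_k$. Blow up $Y$ inside $D$. Let $\Sigma_0$ be the exceptional sphere, and put $v_0=E$.

Join $D,\Sigma_1,\dots,\Sigma_k$ to $\gamma$ by disjoint generic arcs and thicken. If the tube is thin, we obtain disjoint connected open sets $R_0,\dots,R_k$ with $\Sigma_i\subset R_i$, each meeting the tube in $(\text{interval})\times D^3$. The set $R_0$ contains the blown-up disk.

**Lemma 2.2** (after [Wa1]). *There are diffeomorphisms $h_0,\dots,h_k$ of $\widehat W$, with $h_i$ supported in $R_i\setminus(\gamma\times D^3)$, such that $o(h_i)=1$ and*
$$h_{i*}x=x+2(x\cdot F)v_i-2(x\cdot v_i)F-2v_i^2(x\cdot F)F.\tag{2}$$

*Proof.* Choose a loop of arcs in $R_i$, based at $\gamma\cap R_i$ and fixed near the ends, that sweeps out $v_i$. By general position it is a loop of embeddings. Traverse it twice. The normal framing then returns to itself up to homotopy, since $\pi_1SO(3)=\mathbb Z/2$.

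Isotopy extension gives a compactly supported diffeomorphism of $R_i$ that is isotopic to the identity and equals the identity near the tube. It induces $h_i$ on the surgered manifold.

A class $x\in F^\perp$ is represented in the complement of $\gamma$. Its $F$-coordinate is its intersection number with a disk $\Delta$ bounded by $\gamma$. Before surgery $h_i$ is isotopic to the identity, and the cycle $h_i^{-1}\Delta-\Delta$ represents $\pm2v_i$. So $h_{i*}x=x-2(x\cdot v_i)F$, after reversing the loop if necessary.

An isometry is determined by its restriction to $F^\perp$, which gives (2). This isometry is unipotent, so $o(h_i)=1$. ∎

The $h_i$ commute, and $h_1,\dots,h_k$ lie in $G$. A neighborhood of $D$, $\Delta$ and the arc between them is a ball in $Y$. Hence $h_0$ is supported in the second summand of a decomposition
$$\widehat W=Y\#P,\qquad P=(S^2\times S^2)\#\overline{\mathbb{CP}}{}^2\cong\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2.$$
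Put $c_a=E+2aF\in H(P)$ for $a\in\mathbb Z$. By (2), $h_{0*}c_a=c_{a+1}$.

### 2.4. Wall-crossing

The next formula is essentially Ruberman's calculation in [Ru2, §4]. We go through it because we need the sign to be independent of $K$.

**Proposition 2.3.** *There is a sign $\varepsilon$ such that, for every characteristic $K\in H(Y)$ with $K^2=2\chi(Y)+3\sigma(Y)$,*
$$\sum_{a\in\mathbb Z}z(h_0)_{K+c_a}=\varepsilon\,\mathrm{SW}(Y,K).$$

*Proof.* Coboundaries do not affect the left side, so we may choose the base parameter freely. Give $Y$ and $P$ cylindrical ends $S^3\times[0,\infty)$ at the connected sum points, and use parameters that are round and unperturbed on the ends.

Choose a generic parameter $p_Y$ on $Y$. Its moduli space $\mathcal M(Y,K)$ is a finite set of regular irreducible solutions, with signed count $\mathrm{SW}(Y,K)$. On $P$, choose a generic path $p_\tau$ from a parameter $p$ to $h_0p$. Gluing along a neck of length $T$ gives a path $p_Y\#p_\tau$ from a parameter on $\widehat W$ to its image under $h_0$.

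On the neck the scalar curvature is positive and the perturbation vanishes. So the Weitzenböck bound on the $L^2$-norm of the curvature of a solution is independent of $T$. It follows that only a fixed finite set of classes in $\mathcal S(\widehat W)$ can carry solutions, and one large $T$ will serve for all $K$ and $a$.

Since $c_a^2=\sigma(P)$, the Dirac operator of $(P,c_a)$ has index zero and the formal dimension is $-2$. Thus there are no irreducible solutions on $P$ along the path. A reducible solution occurs exactly at the zeros of
$$w_a(p_\tau)=\int_P(2\pi c_a-\eta_\tau)\wedge\omega_\tau .$$
Here $\eta_\tau$ is the suitably normalized perturbation, and $\omega_\tau$ is the unit self-dual harmonic form with $[\omega_\tau]\cdot F>0$. By genericity these zeros are interior and transverse, and the Dirac operator is invertible at each of them.

In this situation the gluing theorem ([Ru2, §4]; see also [BK]) says the following. For large $T$, the moduli space for $K+c_a$ over the path $p_Y\#p_\tau$ is regular, and gluing identifies it with
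$$\mathcal M(Y,K)\times\{\tau\mid w_a(p_\tau)=0\}.$$
A small perturbation of the base parameter makes it good for all other classes too, without changing these counts.

We now compare signs. The linearized operator of a regular solution, with the path variable included, is invertible. Scaling the spinor to zero deforms it to the sum of a Dirac operator and an operator on forms. The sign of the solution is found by transporting the trivialization of the determinant line along this deformation, and comparing it with the orientation given by the complex structure and by $H^0\oplus H^+$.

For the solution glued from $(x,\tau)$, the operator is glued from that of $x$ and that of the reducible on $P$. The second operator is invertible, when constant gauge transformations are counted on the $Y$ side. It is also already split into a complex-linear part and a part on forms. Linear gluing therefore identifies the determinant lines on $\widehat W$ and on $Y$ throughout the deformation.

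At the end of the deformation this identification is complex linear on the Dirac part, so it preserves orientation there for every $K$ and $a$. On forms, it identifies $H^0\oplus H^+(Y)$ with the quotient of $H^0\oplus H^+(Y)\oplus\mathbb R\omega_\tau$ by the derivative along the path. The sign of this identification depends only on the sign of $dw_a/d\tau$. So the glued solution has sign
$$\varepsilon_0\cdot\mathrm{sign}(x)\cdot\mathrm{sign}(dw_a/d\tau),$$
where $\varepsilon_0$ depends only on the chosen orientations of $H^+(Y)$ and $H^+(\widehat W)$.

Finally, $w_a(h_0p)=w_{a-1}(p)$, and $w_a(p)$ is a strictly increasing affine function of $a$. The total signed number of zeros is therefore
$$\tfrac12\sum_a\big(\mathrm{sign}\,w_{a-1}(p)-\mathrm{sign}\,w_a(p)\big)=-1.$$
The proposition follows with $\varepsilon=-\varepsilon_0$. ∎

This one calculation determines $\zeta$ on the diffeomorphisms we need. For $c\in F^\perp$ put $t[c]=[c+2F]$. We regard $\mathcal{SW}_Y$ as an element of $\mathbb Q[\mathcal S(W)]$.

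**Proposition 2.4.** *After changing $\zeta$ by a coboundary, the following holds. If $g\in G$ commutes with $h_0$ and $g_*F=F$, then $\zeta(g)$ is supported on $F^\perp$ and*
$$(t-1)\zeta(g)=\varepsilon\,(g-1)\,\mathcal{SW}_Y.\tag{3}$$

*Proof.* Consider the following subsets of $\mathcal S(\widehat W)$, with $K$ ranging as in Proposition 2.3:
$$\mathcal S'=\{c\mid c\cdot F\ne0\},\qquad \mathcal S''=\{K+c_a\mid a\in\mathbb Z\}.$$
Each is preserved by $h_0$ and by every $g$ in the statement. Their union contains $\mathcal S(W)+E$. By (2), all orbits of $h_0$ in these sets are infinite. Hence $h_0-1$ is injective on $\mathbb Q[\mathcal S'\cup\mathcal S'']$.

We claim that the image of $z(h_0)$ in the coinvariants $\mathbb Q[\mathcal S'/\langle h_0\rangle]$ is zero. Use Lemma 2.2 to construct a diffeomorphism $h$ commuting with $h_0$ from a sphere in some nonzero class $v\in H(Y)$. By (1), the image of $z(h_0)$ is invariant under $h$.

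The $H(Y)$-component of $c\in\mathcal S'$ is unchanged by $h_0$, whereas $h$ translates it by $2(c\cdot F)v$. So $h$ has no finite orbit on $\mathcal S'/\langle h_0\rangle$. Since $z(h_0)$ has finite support, the claim follows.

By the claim and Proposition 2.3, the component of $z(h_0)$ on $\mathcal S'\cup\mathcal S''$ equals
$$\varepsilon\sum_K\mathrm{SW}(Y,K)[K+E]+(h_0-1)u$$
for some $u\in\mathbb Q[\mathcal S'\cup\mathcal S'']$. Subtract the coboundary of $u$ from $z$, and apply (1) to $h_0$ and $g$. On $\mathcal S'$ we get $(h_0-1)z(g)=0$, so $z(g)$ vanishes there. On $\mathcal S''$ we get (3). ∎

### 2.5. Vanishing under stabilization

**Corollary 2.5.** *If $N\ge3$, then $s_{N-1}^*\kappa_q=0$ in $H^k(B\pi_0G_{N-1};\mathbb Q)$.*

*Proof.* Take $Y=X_{N-1}$. This is a connected sum of two manifolds with $b^+>0$, so $\mathcal{SW}_Y=0$.

Place $\gamma$ and its arc to $D$ in the collar used to define $s_{N-1}$. Every $g$ in the image of $s_{N-1}$ then fixes $F$, and its support is disjoint from that of $h_0$. Since $t-1$ is injective, (3) gives $\zeta(g)=0$. ∎

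## 3. Calculation

### 3.1. Multiple mapping tori

Keep the notation of §2.3. The diffeomorphisms $h_1,\dots,h_k$ define a homomorphism $\mathbb Z^k\to G^\delta$. Let
$$\alpha(Y)\in H_k(BG^\delta;\mathbb Z)$$
be the image of the fundamental class of $T^k=B\mathbb Z^k$. It may depend on the spheres $\Sigma_j$ and on the other choices. Its pairing with $\kappa_q$ depends only on $\mathcal{SW}_Y$ and the classes $v_j$.

**Proposition 3.1.** *There is a constant $C_q>0$ such that*
$$\langle\kappa_q,\alpha(Y)\rangle=C_q\sum_{K_1,\dots,K_k}\varphi_q(K_1,\dots,K_k)\,\det(K_i\cdot v_j)\prod_{i=1}^k\mathrm{SW}(Y,K_i),\tag{4}$$
*where the $K_i$ range over the basic classes of $Y$. In particular, the pairing is zero if no two distinct basic classes are congruent mod $q$.*

*Proof.* By (2), $h_j[K]=t^{-K\cdot v_j}[K]$. Hence Proposition 2.4 gives
$$\zeta(h_j)=\varepsilon\sum_K\mathrm{SW}(Y,K)\,\frac{t^{-K\cdot v_j}-1}{t-1}\,[K].\tag{5}$$

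Put $n=q\prod p_{ij}$. The form $\varphi_q$ depends only on residues mod $n$. So we may replace $\zeta|_{\mathbb Z^k}$ by its image $\bar\zeta$ in the $\mathbb Z^k$-module $\mathbb Q[F^\perp/nF^\perp]$.

On this module $t^n=1$, and $\pi=\frac1n\sum_{a=0}^{n-1}t^a$ is an equivariant projection. The operator $t-1$ is invertible on $\ker\pi$, so (3) shows that $(1-\pi)\bar\zeta$ is a coboundary. We may therefore replace $\bar\zeta$ by $\pi\bar\zeta$.

The group $\mathbb Z^k$ acts trivially on the image of $\pi$. By (5),
$$\pi\bar\zeta(h_j)=-\varepsilon\sum_K\mathrm{SW}(Y,K)(K\cdot v_j)\,\pi[K].$$
Evaluate the cup power on the fundamental cycle $\sum_{\rho\in\mathfrak S_k}\mathrm{sign}(\rho)[h_{\rho(1)}|\cdots|h_{\rho(k)}]$. The result is
$$\sum_{K_1,\dots,K_k}\varphi_q(\pi[K_1],\dots,\pi[K_k])\,\det(K_i\cdot v_j)\prod_i\mathrm{SW}(Y,K_i).$$

A congruence in $H(Y)\oplus\mathbb ZF$ holds exactly when it holds in each summand. Hence
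$$\varphi_q(\pi[K_1],\dots,\pi[K_k])=C_q\,\varphi_q(K_1,\dots,K_k),$$
where $C_q>0$ is the proportion of $(a_1,\dots,a_k)\in(\mathbb Z/n)^k$ with $a_i\equiv a_j\pmod{qp_{ij}}$ for all $i<j$. This proves (4).

If distinct basic classes are incongruent mod $q$, only tuples with $K_1=\dots=K_k$ occur in (4). Their determinants vanish. ∎

### 3.2. Key calculation

Symmetries of $\mathcal{SW}_Y$ tend to make the terms of (4) cancel. We avoid this by using the following lattice. Let $e_1,\dots,e_k$ be the standard basis of $\mathbb Z^k$, and put
$$\Lambda=\mathbb Z^k+\sum_{i<j}\mathbb Z\,\frac{e_i-e_j}{p_{ij}}\subset\mathbb Q^k.$$

**Lemma 3.2.** *Let $u\in\mathbb Z^k$ have all entries in $[-2,2]$. Then $u\in p_{ij}\Lambda$ if and only if $u$ is an integer multiple of $e_i-e_j$.*

*Proof.* The primes are distinct, so the $p_{ij}$-torsion of $\Lambda/\mathbb Z^k$ is generated by $(e_i-e_j)/p_{ij}$. Thus $u\in p_{ij}\Lambda$ exactly when $p_{ij}$ divides $u_i+u_j$ and all $u_l$ with $l\ne i,j$. These integers have absolute value at most $4$, and $p_{ij}\ge5$. ∎

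Let $Y_0$ be closed with $b^+(Y_0)\ge2$ and $\mathcal{SW}_{Y_0}\neq0$. Let $\iota:\Lambda\to H(Y_0)$ be an embedding onto a direct summand, and put $x_j=\iota(e_j)$.

**Theorem 3.3.** *Suppose that no two distinct basic classes of $Y_0$ are congruent mod $q$. Let $Y$ be closed, with an isometry $H(Y)\cong H(Y_0)$ under which*
$$\mathcal{SW}_Y=\mathcal{SW}_{Y_0}\cdot\prod_{j=1}^k\big([2qx_j]-1+[-2qx_j]\big).\tag{6}$$
*Form $\alpha(Y)$ from spheres whose classes satisfy $d:=\det(x_i\cdot v_j)\ne0$. Then*
$$\langle\kappa_q,\alpha(Y)\rangle=C_q\,(2q)^k\,d\;2^{k+1}(2-k)\sum_B\mathrm{SW}(Y_0,B)^k\ne0 .$$

*Proof.* Substitute (6) into (4) and expand multilinearly. The terms are indexed by
$$K_i=B_i+2q\,\iota(u^{(i)}),\qquad B_i\text{ basic for }Y_0,\quad u^{(i)}\in\{-1,0,1\}^k.$$
The $i$-th factor has coefficient $\mathrm{SW}(Y_0,B_i)\prod_j(-1)^{1+u^{(i)}_j}$.

We first find the terms with $\varphi_q=1$. The congruences mod $q$ say that all $B_i$ equal one class $B$. Since $\iota(\Lambda)$ is a summand, Lemma 3.2 turns the congruence mod $p_{ij}$ into
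$$u^{(i)}-u^{(j)}=\lambda_{ij}(e_i-e_j),\qquad\lambda_{ij}=\lambda_{ji}\in\mathbb Z.$$
Adding these equations around three distinct indices $i,j,l$ gives $\lambda_{ij}=\lambda_{jl}=\lambda_{li}$. So all $\lambda_{ij}$ equal one integer $\lambda$. The contributing terms are therefore exactly those with
$$u^{(i)}=w+\lambda e_i,\qquad w_j,\ w_j+\lambda\in\{-1,0,1\}\ \text{ for all } j.$$
The product of the $k$ coefficients is
$$\mathrm{SW}(Y_0,B)^k\,(-1)^{k^2+k\sum_jw_j+k\lambda}=\mathrm{SW}(Y_0,B)^k.$$

Next we compute the determinant. Define $b\in\mathbb Q^k$ by $B\cdot v_l=2q\sum_jb_j\,(x_j\cdot v_l)$ for all $l$. Then
$$\det(K_i\cdot v_l)=(2q)^kd\,\det\big(\lambda\delta_{ij}+b_j+w_j\big)=(2q)^kd\;\lambda^{k-1}\Big(\lambda+\sum_j(b_j+w_j)\Big).$$

For fixed $\lambda\in\{0,\pm1,\pm2\}$ there are $(3-|\lambda|)^k$ choices of $w$, and each $w_j$ has mean $-\lambda/2$. The sum over $w$ and $\lambda$ is thus $(2q)^kd$ times
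$$\sum_{\lambda=-2}^{2}(3-|\lambda|)^k\Big(\big(1-\tfrac k2\big)\lambda^k+\lambda^{k-1}\sum_jb_j\Big)=\big(1-\tfrac k2\big)2^{k+2}.$$
The terms involving $b$ cancel because $k-1$ is odd. Summing over $B$ gives the formula. It is nonzero because $k$ is even and $k\neq2$. ∎

### 3.3. Comparing two smooth structures

To obtain classes in the kernel of stabilization, we choose the same spheres in two smooth structures. The argument is modeled on the proof of the cork theorem [CFHS, Ma].

**Lemma 3.4.** *Let $Y,Y'$ be closed and indefinite with $Y\#S^2\times S^2\cong Y'\#S^2\times S^2$, and fix an isometry $H(Y)\cong H(Y')$. Let $v_1,\dots,v_k$ be pairwise orthogonal classes, and suppose there are classes $l_i$ with $l_i\cdot v_j=\delta_{ij}$. Then there are decompositions*
$$Y=U\cup V,\qquad Y'=U\cup V'$$
*into compact connected 4-manifolds glued along $\partial U$, such that:*

1. *$U$ contains disjoint immersed spheres that represent $v_1,\dots,v_k$ in both $Y$ and $Y'$;*
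2. *$V$ and $V'$ are homeomorphic relative to the boundary;*
3. *$V\#S^2\times S^2$ and $V'\#S^2\times S^2$ are diffeomorphic relative to the boundary.*

*Proof.* By [Wa1, Theorem 2], every isometry of $H(Y\#S^2\times S^2)$ is induced by a diffeomorphism. So we may identify both stabilized manifolds with one manifold $Z$, compatibly with the given isometry and with the identity of $H(S^2\times S^2)$.

Let $A\subset Z$ be $S^2\times\mathrm{pt}$ in the first decomposition, and let $A'$ be $\mathrm{pt}\times S^2$ in the second. Then $A\cdot A'=1$. Surgery on $A$ gives $Y$, and surgery on $A'$ gives $Y'$.

We use Casson's observation [Ca] that a finger move between two sheets imposes on the fundamental group of the complement the relation that the corresponding meridians commute.

The group $\pi_1(Z\setminus(A\cup A'))$ is perfect, since $[A]$ and $[A']$ span a unimodular sublattice. Each of the two spheres has simply-connected complement. So this group is generated by finitely many meridians of $A$, and also by finitely many meridians of $A'$. Finitely many finger moves of $A$ through $A'$ make the group abelian, and hence trivial. These moves change $A$ by an isotopy. We may thus assume that $Z_0=Z\setminus(A\cup A')$ is simply connected.

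The classes $v_i$ and $l_i$ are orthogonal to $A$ and $A'$, so they lift to $H_2(Z_0)$. Represent the lift of $v_1$ by an immersed sphere $\Sigma_1\subset Z_0$. Its complement has perfect fundamental group, because $l_1\cdot v_1=1$. Finger moves of $\Sigma_1$ through itself make this complement simply connected.

The classes $v_i,l_i$ with $i>1$ are orthogonal to $\Sigma_1$, so they lift to its complement. Continuing inductively, we get disjoint spheres $\Sigma_1,\dots,\Sigma_k$ with simply-connected complement in $Z_0$. Join them by $k-1$ arcs, and let $U$ be a regular neighborhood of the result. This gives (1).

Put $Z_1=Z\setminus\mathrm{Int}\,U$. Let $V$ and $V'$ be the results of surgery on $A$ and $A'$ in $Z_1$. All three manifolds are simply connected.

The traces of the two surgeries form a cobordism from $V$ to $V'$ relative to the boundary. It has one 2-handle and one 3-handle, with algebraic intersection 1, so it is an h-cobordism. Freedman's theorem [FQ, Theorem 7.1A] gives (2).

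Finally, $Z_1$ is obtained from $V$ by surgery on a null-homotopic circle. So it is the connected sum of $V$ with an $S^2$-bundle over $S^2$ having $A$ as a fiber. If $V$ is not spin, the two bundles give diffeomorphic sums relative to the boundary [Wa1]. If $V$ is spin, the bundle must be trivial, because $A'\cdot A$ is odd and $A'\cdot A'$ is even. The same reasoning applies to $V'$, which proves (3). ∎

**Proposition 3.5.** *In Lemma 3.4, suppose that $Y\#S^2\times S^2\cong X_N$. Then $\alpha(Y)$ and $\alpha(Y')$ can be formed from spheres in the classes $v_j$ so that*
$$\alpha(Y')-\alpha(Y)\in H_k(BG_N^\delta;\mathbb Z)$$
*maps to zero in the homology of $BG_{N+1}^\delta$ and of $B\mathrm{Homeo}_\partial(\mathring X_N)^\delta$.*

*Proof.* Carry out the construction of §2.3 inside $U$, using the same data for $Y$ and $Y'$. Place $D$ in a collar of $\partial U$ that misses the tube and $R_1,\dots,R_k$. Identify each of the two punctured surgered manifolds with $\mathring X_N$, respecting collars of the boundary spheres. This gives two homomorphisms $\mathbb Z^k\to G_N^\delta$.

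Extend the homeomorphism in (2) by the identity. The result is an element of $\mathrm{Homeo}_\partial(\mathring X_N)$ that conjugates one homomorphism to the other.

Now regard the collar of $\partial U$ as part of $V$ and of $V'$. Stabilization replaces these punctured pieces by punctured copies of $V\#S^2\times S^2$ and $V'\#S^2\times S^2$. By the disk theorem, the diffeomorphism in (3) can be chosen to match the punctures. Extending it by the identity gives an element of $G_{N+1}$ that conjugates the two stabilized homomorphisms.

Conjugate homomorphisms induce the same map on group homology, and the proposition follows. ∎

## 4. Proof of the main results

The remaining input is the following statement, whose proof is postponed to Section 5.

**Theorem 4.1.** *For each closed $X$ there is an integer $N_0\ge3$ with the following property. Let $N\ge N_0$, with $b^+(X)+N$ even. Then there are a closed manifold $Y_0$ and a direct summand $L\subset H(Y_0)$ such that:*

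1. *$Y_0\#S^2\times S^2\cong X_N$ and $\mathcal{SW}_{Y_0}\ne0$.*
2. *The intersection form vanishes on $L$, and $\operatorname{rank}L\ge N-N_0$.*
3. *For any nonzero $y_1,\dots,y_r\in L$, there are a closed $Y$ with $Y\#S^2\times S^2\cong X_N$ and an isometry $H(Y)\cong H(Y_0)$ under which*
$$\mathcal{SW}_Y=\mathcal{SW}_{Y_0}\cdot\prod_{j=1}^r\big([2y_j]-1+[-2y_j]\big).$$

*Proof of Theorem 1.2.* Take $N_0$, $Y_0$ and $L$ from Theorem 4.1. Since $\operatorname{rank}L\ge k$, there is an embedding $\iota:\Lambda\to L$ onto a direct summand. Let $l_1,\dots,l_k$ be a basis of its image.

By unimodularity there are classes $v_j'$ with $l_i\cdot v_j'=\delta_{ij}$. Put
$$v_j=v_j'-\sum_{i<j}(v_i'\cdot v_j')\,l_i .$$
Since the form vanishes on $L$, these classes are pairwise orthogonal and still satisfy $l_i\cdot v_j=\delta_{ij}$. Moreover, for $x_i=\iota(e_i)$ we have $\det(x_i\cdot v_j)=\pm[\Lambda:\mathbb Z^k]\ne0$.

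Choose primes $q_m$ and manifolds $Y_m$ for $m\ge1$ inductively.

- Take $q_m$ larger than all $p_{ij}$, and so large that it divides no nonzero difference of basic classes of any one of $Y_0,\dots,Y_{m-1}$.
- Obtain $Y_m$ from Theorem 4.1(3) with $y_j=q_mx_j$ for $j=1,\dots,k$.

The manifold $Y_0$ is indefinite, since $L\neq0$. So Proposition 3.5 applies to the pair $Y_0,Y_m$. With the spheres it provides for this pair, define
$$\beta_m=\alpha(Y_m)-\alpha(Y_0).$$
Then (a) and (b) hold.

Proposition 3.1 and Theorem 3.3 are valid for every choice of spheres in the classes $v_j$. They give
$$\langle\kappa_{q_m},\beta_m\rangle\ne0,\qquad\langle\kappa_{q_m},\beta_l\rangle=0\quad\text{for }l<m.$$
Take a nontrivial finite linear combination of the $\beta_l$, and let $m$ be the largest index that occurs. The combination pairs nontrivially with $\kappa_{q_m}$. This class is defined on $B\pi_0G_N$, and by Corollary 2.5 it vanishes on the image of $H_k(B\pi_0G_{N-1};\mathbb Q)$. This proves (c). ∎

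*Proof of Theorem 1.1.* The maps $BG_N^\delta\to BG_N\to B\pi_0G_N$ commute with stabilization. Suppose that $b^+(X)+N$ is even. In the rational homology of each of the three spaces, the images of the $\beta_m$ lie in the kernel of $s_{N,*}$ and are independent modulo the image of $s_{N-1,*}$. This gives the assertion about kernels.

If $b^+(X)+N$ is odd, the same statement for $N+1$ gives the assertion about cokernels. ∎

*Proof of Corollary 1.4.* The oriented frame bundle of $X_N$ is connected, and its fundamental group has order at most 2. Hence $\pi_0G_N\to\pi_0\mathrm{Diff}^+(X_N)$ is onto with finite kernel, so it is an isomorphism on rational homology.

By Theorem 1.2(c), the images of the $\beta_m$ in $H_k(B\mathrm{Diff}^+(X_N);\mathbb Q)$ are therefore independent. By Theorem 1.2(a), they lie in the stated kernel. ∎

## 5. Manifolds with a prescribed stabilization

We now prove Theorem 4.1. As in [KL, §6], we use fiber sums along surfaces of genus at least 2. Varying the genus of the last sum lets us reach every large $N$ of the right parity. Its rim tori supply the summand $L$.

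We use the following known results.

**(K) Knot surgery.** Let $Z$ be closed with $b^+(Z)\ge2$, and let $T\subset Z$ be a torus of square zero with simply-connected complement. Let $Z_J$ be obtained by knot surgery along $T$ with a knot $J$. Then $Z_J$ is simply connected. The natural degree-one map $Z_J\to Z$ induces an isometry under which
$$\mathcal{SW}_{Z_J}=\mathcal{SW}_Z\cdot\Delta_J([2T]),$$
where $\Delta_J$ is the symmetrized Alexander polynomial. This is due to Fintushel and Stern [FS1]; see [FS2, Ni] for the form that does not assume a cusp neighborhood. Simple type is preserved. Furthermore, $Z_J\#S^2\times S^2\cong Z\#S^2\times S^2$ by [Bay, Theorem 1].

**(F) Fiber sums.** Let $M,M'$ be closed. Let $C\subset M$ and $C'\subset M'$ be square-zero surfaces of genus $g\ge2$ with simply-connected complements, and let $Y$ be a fiber sum along them.

- Suppose that $M$ and $M'$ have $b^+\ge2$ and simple type. If they have basic classes pairing to $2g-2$ with $C$ and $C'$ respectively, then $\mathcal{SW}_Y\ne0$. This follows from the product formula of [MST], as stated in [KL, Proposition 6.1]. Each factor in that formula is a single invariant, since adding a nonzero multiple of the surface to such a class changes its square.
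- Suppose that $M$ is spin, and that $Y$ is spin exactly when $M'$ is. Then $Y\#S^2\times S^2\cong M\#M'\#2g(S^2\times S^2)$. This is due to Mandelbaum and Gompf; see [Go1] and [KL, Proposition 6.4].

**(P) Positive signature.** There is a closed spin symplectic manifold $M_+$ with $\sigma(M_+)>0$ that contains a symplectic square-zero surface of some genus $g_0\ge2$ with simply-connected complement. See [PPX] and [KL, Lemma 6.3].

By a *nucleus* we mean a regular neighborhood of a cusp fiber and a section in an elliptic $K3$ surface. The $K3$ surface contains a second nucleus disjoint from the standard one [GM].

Let $Z$ be a closed manifold containing a nucleus, with regular fiber $T$ and section $S$. The complement of $T$ is simply connected, since the sphere $S$ meets $T$ once. For $g\ge2$, let $Z(g)$ be the result of knot surgery along $T$ with the $(2,2g-1)$ torus knot. This knot is fibered of genus $g-1$.

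**Lemma 5.1.** *The surgered nucleus contains a square-zero surface $C$ of genus $g$ whose complement in $Z(g)$ is simply connected. If $b^+(Z)\ge2$ and $\mathcal{SW}_Z\ne0$, then some basic class of $Z(g)$ pairs to $2g-2$ with $C$.*

*Proof.* Cap the punctured section with a minimal Seifert surface. This gives a surface of genus $g-1$ and square $-2$. Smooth its intersection with another regular fiber to obtain $C$, which has genus $g$ and class $S+T$. The cusp fiber is a topological sphere meeting $C$ transversely once, so the complement of $C$ is simply connected.

In $Z$, the classes $T$ and $S+T$ are represented by square-zero tori. By the adjunction inequality, every basic class $B$ of $Z$ is orthogonal to both. By (K), $B+(2g-2)T$ is then a basic class of $Z(g)$, and it pairs to $2g-2$ with $C$. ∎

For the standard nucleus of $K3$, this construction is a symplectic sum. So $K3(g)$ and $C$ can be taken symplectic [FS1, Go2].

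*Proof of Theorem 4.1.* We first adjust the signature. Form a symplectic fiber sum of $a\ge0$ copies of $M_+$ and $b\ge1$ copies of $K3(g_0)$, along their surfaces of genus $g_0$. Choose the gluings so that the sum is spin [Go2].

The sum is simply connected, has $b^+\ge2$, and contains the unused second nucleus of a copy of $K3$. Its signature is $a\,\sigma(M_+)-16b$, which can be any multiple of 16. If $X$ is not spin, we also blow up a positive number of points outside that nucleus.

In this way we obtain a symplectic manifold $Z$ that contains a nucleus, has $\sigma(Z)=\sigma(X)+16$, and is spin exactly when $X$ is. By Taubes's theorems [Ta], $Z$ has simple type and $\mathcal{SW}_Z\ne0$.

The manifolds $Z\#K3$ and $X$ have the same signature and type. By [Wa2], there are integers $e$ and $n_0\geq0$ with
$$Z\#K3\#n(S^2\times S^2)\cong X_{n+e}\qquad\text{for all }n\ge n_0.$$
Since $b^+(Z)$ is odd, $b^+(X)+e$ is even. Put $N_0=|e|+n_0+4$. Every $N$ in the statement can then be written as $N=2g+e$, with $g\ge2$, $2g\ge n_0$ and $2g\ge N-N_0$.

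Let $Y_0$ be the fiber sum of $Z(g)$ and $K3(g)$ along the surfaces of Lemma 5.1. Choose it to be spin when $X$ is spin. Otherwise it contains an exceptional sphere and is not spin. By Lemma 5.1 and (F), $\mathcal{SW}_{Y_0}\ne0$. By (F) and (K),
$$Y_0\#S^2\times S^2\cong Z(g)\#K3(g)\#2g(S^2\times S^2)\cong Z\#K3\#2g(S^2\times S^2)\cong X_N.$$
This proves (1).

Write
$$Y_0=V_-\cup\big(S^1\times C\times[0,r]\big)\cup V_+,$$
where $V_\pm$ are the simply-connected complements of the two surfaces. Let $L$ be the image of the map $H_1(C)\to H(Y_0)$ that sends a curve $\mu$ to the rim torus $S^1\times\mu$. Rim tori at different levels are disjoint, so the form vanishes on $L$.

For a curve $\nu\subset C$, cap the annulus $\mathrm{pt}\times\nu\times[0,r]$ with null-homotopies in $V_\pm$. The resulting sphere has intersection number $\pm\,\mu\cdot\nu$ with $S^1\times\mu$. Hence $L$ is a direct summand of rank $2g$. This proves (2).

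For (3), write $y_j=n_j[S^1\times\mu_j]$, where $n_j\geq1$ and $\mu_j$ is a non-separating simple closed curve. Let $T_j=S^1\times\mu_j\times\{j-\frac12\}$. By Seifert's realization theorem there is a knot $J_j$ with
$$\Delta_{J_j}(t)=t^{n_j}-1+t^{-n_j}.$$
Perform the knot surgeries along $T_1,\dots,T_r$ in order. In the $j$-th surgery, match the circle factors and glue the meridian of $J_j$ to the push-off of $\mu_j$ towards level $j-1$. We must check that (K) applies at each step.

Suppose that, after the first $j-1$ surgeries, the part of the manifold below level $j-1$ is simply connected. This is true for $j=1$. Choose a curve $\nu$ meeting $\mu_j$ once. The annulus $\mathrm{pt}\times\nu\times[j-1,r]$ can be capped off at both ends, giving a sphere that meets $T_j$ once. So $T_j$ has simply-connected complement, and (K) applies.

Now consider the part below level $j$. With $T_j$ removed, its fundamental group is normally generated by the meridian of $T_j$. The circle factor and the push-off of $\mu_j$ are null-homotopic in it. After the surgery the meridian of $J_j$ is therefore trivial, and so is the image of the whole knot group. This image contains the longitude of $J_j$, which is glued to the meridian of $T_j$. Hence the part below level $j$ is simply connected after the surgery, and the induction continues.

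Applying (K) $r$ times gives (3). ∎
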